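\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{definition}[propo]{Definition}
\newtheorem{thm}[propo]{Theorem}
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\ind{{\mathbb I}}
\def\cX{{\cal X}}
\def\cE{{\cal E}}
\def\cL{{\cal L}}
\def\cG{{\cal G}}
\def\cB{{\cal B}}
\def\sP{{\sf P}}
\def\sI{{\sf I}}
\def\sZ{{\sf Z}}
\def\bw{{\bf w}}
\def\de{{\rm d}}
\def\da{{\partial a}}
\def\eps{\epsilon}
\def\hp{\widehat{p}}
\def\drec{d_{\rm rec}}

\begin{document}

\title{Sampling from Sparse Posteriors up to the Dynamical Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_n$ be iid discrete random variables, observed through $O(n)$ noisy functions of small random subsets. We prove that their joint posterior can be sampled in polynomial time, with vanishing total variation error, provided density evolution has a unique and stable fixed point at every density of observations up to the given one. The algorithm is a form of simulated annealing, and it also computes the likelihood within a factor $1+o(1)$. The main step shows that the equilibrium correlations of Glauber dynamics fall to order $1/n$ in polynomial time.

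As a consequence, the Potts antiferromagnet and the diluted $k$-spin glass ($k$ even) on Erd\H{o}s--R\'enyi graphs can be sampled in polynomial time throughout the non-reconstruction phase. Proper $q$-colorings can be sampled in time $n^{O(\log n)}$ up to the reconstruction threshold, which is average degree $(1+o_q(1))\,q\log q$.
\end{abstract}

\section{Introduction}

Many problems in coding, sensing and network analysis ask for the values of $n$ hidden variables, given noisy observations that each involve a few of them. Montanari \cite{Mon08} studied the posterior of such systems on sparse random graphs. He proved that, after a small perturbation, a bounded number of variables are nearly independent, and that the law of their marginals is a mixture of fixed points of density evolution.

This describes the posterior locally. The computational problem is global: \emph{draw a sample from the joint law of all $n$ variables, and compute its normalization}. Statistical physics predicts a sharp boundary for this task \cite{KMRSZ07,MS06}. Local Markov chains should equilibrate as long as density evolution has a single fixed point. When a second one appears, the posterior should shatter into clusters and the chains should be trapped. This point is called the dynamical, clustering or reconstruction threshold. It can lie far beyond the region of worst-case correlation decay on which most rigorous samplers rely.

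This paper proves the algorithmic half of the prediction, for arbitrary finite alphabets and arbitrary observations with bounded likelihood ratios. The rest of the introduction gives examples and an informal summary. Formal statements are in Section \ref{sec:def} and proofs in Sections \ref{sec:comp} to \ref{sec:models}.

\subsection{Motivating examples}

{\bf Codes, tests and communities.}
Low-density generator matrix codes on a binary symmetric channel, and noisy group testing, are among the systems of \cite{Mon08}. Our framework also contains the stochastic block model with any positive connectivity matrix. In each case we give a sampler under a condition that involves only density evolution.

\medskip\noindent
{\bf Diluted spin glasses.}
Consider a random $k$-uniform hypergraph of average degree $d$, with uniform couplings $\pm1$, at inverse temperature $\beta$. For $k=2$ the high temperature phase is $d\tanh^2\beta<1$ \cite{GT04}. Glauber dynamics was analyzed for $\beta=O(1/d)$ in \cite{EZ24}, and for $\beta\le c/\sqrt d$, with a small constant $c$, in \cite{LMRW24}. We cover the whole phase, at every $d$.

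For larger $k$ the threshold is a discontinuous transition. In such models samplers based on decimation or diffusion are predicted to fail strictly earlier \cite{RS09,GDKZ24}. We reach the threshold itself.

\medskip\noindent
{\bf Colorings and the Potts model.}
Efthymiou \cite{Eft16} samples $q$-colorings of $G(n,d/n)$ in polynomial time for $q\ge(1+\eps)d$ and $d$ large. His method extends to other symmetric models in the conjectured tree uniqueness region \cite{Eft22}. Reconstruction only starts at $d\sim q\log q$ \cite{Sly09,Eft15}. We reach the reconstruction threshold in polynomial time at every positive temperature, and in quasi-polynomial time for proper colorings. For recent progress beyond uniqueness on random regular graphs, in particular for the hard-core model, see \cite{CCCYZ25,CWZ26}.

\subsection{An informal overview}

Start Glauber dynamics for the posterior at the hidden vector $X$, and let $W_t$ be its state at time $t$. We treat $W_t$ as side information about $X$ and ask what it is worth.
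\begin{quote}\emph{
If density evolution has a unique and stable fixed point, then after polynomial time $W_t$ carries information $O(1/n)$ about a bounded random set of variables.}
\end{quote}
Uniqueness easily gives $o(1)$, in the spirit of \cite{MS06,LMRRW24}. That argument only looks at a tree-like neighborhood and does not reach $1/n$. We obtain $1/n$ from a cavity recursion for the dynamics. Removing the neighborhood of a variable changes the posterior by a bounded factor, so it changes the time scale of the dynamics by a bounded factor. In exchange, stability halves the information. After $O(\log n)$ such steps the information is $O(1/n)$, and only a polynomial factor in time has been spent.

The algorithm adds the observations in $n$ small batches and runs the dynamics between batches. Each batch costs relative entropy $O(1/n)$. The total is therefore bounded, and importance weights remove it.
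\begin{quote}\emph{
If the fixed point is unique and stable at all densities up to the given one, the posterior can be sampled in polynomial time.}
\end{quote}

Several ingredients come from earlier work. The use of revealed variables to control correlations, and the overlap bound in Lemma \ref{lem:pins}(a), are from \cite{Mon08}. Contraction by cavity steps is modeled on Talagrand's high temperature arguments \cite{Tal03}. Comparison of Dirichlet forms is classical \cite{DS93}. Adding edges gradually and using contiguity with a planted model appear in \cite{Eft16,Eft22}. The algorithm combines the weights of \cite{RR55,Nea01}, and the last step of its analysis is in the spirit of \cite{CD18}. Annealing without worst-case mixing was analyzed for spherical spin glasses in \cite{HMRW25}.

\section{Definitions and main results}\label{sec:def}

Throughout, $|\cdot|$ is the Euclidean norm and $e_x$ is the point mass at $x$. For a function $w$ and a signed measure $m$ on the same finite set, we write $w[m]=\sum_xw(x)m(x)$.

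\subsection{Sparse systems of observations}

The variables $X_1,\dots,X_n$ are iid with law $p$, of full support on a finite set $\cX$. Each $X_i$ is sent through an arbitrary memoryless channel with output $Z_i$, and $p_i=\prob\{X_i\in\cdot\,|Z_i\}$.

For $k\ge1$, let $\pi_k$ be a finite measure on permutation invariant functions $\psi:\cX^k\to[M^{-1/2},M^{1/2}]$. We assume that the total masses $\alpha_k$ satisfy $\sum_k\alpha_kz^k<\infty$ for all $z$. Fix a density parameter $\lambda\in[0,1]$. Given $X$, the function nodes $a=(\psi_a,\da)$, with $\da\in[n]^k$, form a Poisson process of intensity
\begin{equation}\label{eq:intensity}
\lambda\, n^{1-k}\,\psi(X_{\da})\,\pi_k(\de\psi)\,.
\end{equation}
The data $Y$ consist of the function nodes and the $Z_i$. The system of interest is $\lambda=1$. Under the \emph{reference law}, the factor $\psi(X_{\da})$ is omitted from (\ref{eq:intensity}).

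Put $\alpha=\sum_k\alpha_k$, $\hp_x=n^{-1}\sum_ie_{x_i}$ and $\Theta(\nu)=\sum_k\int\psi[\nu^{\otimes k}]\,\pi_k(\de\psi)$. The posterior is
\begin{equation}\label{eq:posterior}
\mu(x)=\frac1{\sZ}\prod_ip_i(x_i)\prod_a\psi_a(x_{\da})\;e^{-\lambda n(\Theta(\hp_x)-\alpha)}\,,
\end{equation}
where $\sZ$ is the likelihood of $Y$ relative to the reference law. We write $\mu_i$ for its marginals.

Suppose that the graph is independent of $X$ and that node $a$ reports a sample from a kernel $Q(\,\cdot\,|X_{\da})$, as in \cite{Mon08}. Then $\psi_a$ is the likelihood ratio of that sample and $\Theta$ is constant on probability vectors. Poisson distributed arities are allowed. Compared with \cite{Mon08}, we Poissonize the graph and require bounded likelihood ratios. The block model is the case $k=2$ with a single function $\psi$.

\emph{Glauber dynamics} for a measure resamples each coordinate at rate one from its conditional law given the others.

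\subsection{Belief propagation and density evolution}

In the \emph{reference tree}, each variable has a Poisson process of function nodes as children, with intensity $\lambda k\pi_k(\de\psi)$. A node of arity $k$ has $k-1$ variables as children. Each variable carries an independent $Z_i$ drawn from its marginal law.

Let $y$ be this tree cut at depth $s$, and let $\sP$ be the law of $y$. Depth counts function nodes. The variables at depth less than $s$ form the \emph{interior} $I$, which contains the root $o$. The $L$ variables at depth $s$ are \emph{leaves}, and their $Z_i$ are discarded. Let $|y|$ be the total number of nodes. Its generating function is a composition of entire functions, so $|y|$ has all exponential moments.

Let $\Theta'(\xi)=\partial\Theta/\partial\nu(\xi)$ at $\nu=p$, and $\overline d=\sum_kk\alpha_k$. For leaf values $x\in\cX^L$ define the vector
\begin{equation}\label{eq:w}
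\bw_y(x)=\sum_{x_I}e_{x_o}\prod_{i\in I}p_i(x_i)\,e^{-\lambda(\Theta'(x_i)-\overline d)}\prod_{a\in y}\psi_a(x_{\da})\,,
\end{equation}
and let $w_y(x)$ be the sum of its coordinates. Belief propagation from the leaves to the root is the map
\[
F_y(\nu_1,\dots,\nu_L)=\bw_y[\otimes_l\nu_l]\big/w_y[\otimes_l\nu_l]\,.
\]
The \emph{planted tree} is the pair $(y,x)$ with law $\sP(\de y)\,w_y(x)\,p^{\otimes L}(x)$. On this tree set
\[
\eps_s(\lambda)=\E\big|F_y(e_{x_1},\dots,e_{x_L})-F_y(p,\dots,p)\big|^2\,.
\]
The two terms are the results of $s$ steps of density evolution, started from full information and from no information. Every fixed point lies between them in the convex order. Hence $\eps_s\to0$ says that the fixed point is unique. This property is called boundary irrelevance in \cite{ACGP21}. By martingale convergence, the law of $F_y(p,\dots,p)$ has a limit $\rho_\lambda$ as $s\to\infty$.

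Let $\omega_l$ be the diameter of the set of values taken by $F_y(\nu_1,\dots,\nu_L)$ when $\nu_l$ ranges over the point masses. It does not depend on $\nu_l$. Define
\[
\chi_y(\rho)=\int w_y[\otimes_l\nu_l]\sum_{l=1}^L\omega_l^2\;\prod_{l=1}^L\rho(\de\nu_l)\,,\qquad
\chi_s(\lambda)=\int\chi_y(\rho_\lambda)\,\sP(\de y)\,.
\]
\begin{definition}
The value $\lambda$ is \emph{regular} if $\lim_s\eps_s(\lambda)=0$ and $\inf_s\chi_s(\lambda)=0$.
\end{definition}
The second condition is linear stability. At an uninformative fixed point it is the Kesten--Stigum condition.

\subsection{Main results}

Let $W_t$ be the state at time $t$ of Glauber dynamics for $\mu$, started at $X$. Given $Y$, this process is stationary.

\begin{thm}\label{thm:dyn}
For every compact set of regular values there are constants $A,C$ such that the following holds for $\lambda$ in that set, $n$ large, $t\ge n^A$ and $k\ge1$. If $j_1,\dots,j_k$ are iid uniform in $[n]$, then
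\begin{equation}\label{eq:dyn}
\E\Big|\prob\{(X_{j_1},\dots,X_{j_k})\in\cdot\,|\,Y,W_t\}-\mu_{j_1}\otimes\cdots\otimes\mu_{j_k}\Big|^2\le\frac{C^k}{n}\,.
\end{equation}
\end{thm}

For $k=1$ the left side is the equilibrium autocorrelation. By Jensen's inequality (\ref{eq:dyn}) also holds without $W_t$. Thus, at regular values, the decoupling principle of \cite{Mon08} needs no perturbation.

We now describe the algorithm, for $\lambda=1$. Assign the function nodes independently and uniformly to batches $\cB_1,\dots,\cB_n$, and put
\[
h_b(x)=e^{-(\Theta(\hp_x)-\alpha)}\prod_{a\in\cB_b}\psi_a(x_{\da})\,,\qquad
\mu^{(0)}=\otimes_ip_i\,,\qquad\mu^{(b)}\propto\mu^{(b-1)}h_b\,.
\]
Then $\mu^{(b)}$ is the posterior of a system with $\lambda=b/n$, and $\mu^{(n)}=\mu$. A \emph{particle} starts at $\sigma_0\sim\mu^{(0)}$ and performs the following steps for $b=1,\dots,n$.
\begin{enumerate}
\item Make $n$ independent runs of Glauber dynamics for $\mu^{(b-1)}$, each of duration $t=n^A$ and started at $\sigma_{b-1}$. Call the endpoints $\sigma^1,\dots,\sigma^n$.
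\item Record $\widehat h_b=n^{-1}\sum_kh_b(\sigma^k)$. Set $\sigma_b=\sigma^k$ with probability proportional to $h_b(\sigma^k)$.
\end{enumerate}
The weight of the particle is $\prod_b\widehat h_b$. The algorithm runs $n$ independent particles. It returns the average $\widehat\sZ$ of their weights, and the final state $\widehat X$ of one particle chosen with probability proportional to its weight. The expected number of single-site updates is $n^{A+4}$. We count arithmetic operations and evaluations of $\psi_a$ and $\Theta$ at unit cost.

\begin{thm}\label{thm:sample}
Assume that every $\lambda\in[0,1]$ is regular. There are $A,C$ such that, for $n$ large,
\[
\E\big\|\prob\{\widehat X\in\cdot\,|Y\}-\mu\big\|_{\rm TV}\le\frac C{\log n}\,,\qquad
\E\big|\widehat\sZ/\sZ-1\big|\le\frac C{\log n}\,.
\]
\end{thm}

Finally we consider two models with no planted vector.
\begin{itemize}
\item The \emph{Potts antiferromagnet} on $G(n,d/n)$, with $q\ge3$ and $\beta\in(0,\infty]$. A map $x:[n]\to[q]$ has weight $e^{-\beta}$ for each monochromatic edge. At $\beta=\infty$ this is the uniform proper coloring.
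\item The \emph{$k$-spin glass}, with $k\ge2$ even and $\beta<\infty$, on the Erd\H{o}s--R\'enyi $k$-uniform hypergraph of average degree $d$. A vector $x\in\{\pm1\}^n$ has weight $\exp(\beta\sum_aJ_a\prod_{i\in\da}x_i)$, with iid uniform signs $J_a$.
\end{itemize}
The associated observation systems have uniform $p$ and no side information. In the first case $\pi_2$ has mass $d/2$ at the function $\psi(x,x')\propto e^{-\beta\ind(x=x')}$ of mean one. In the second, $\pi_k$ has mass $d/(2k)$ at each of $1\pm\tanh\beta\prod_lx_l$. The \emph{reconstruction threshold} $\drec$ is the supremum of the $d$ for which $\eps_s(1)\to0$. For the $2$-spin glass, $\drec=\tanh^{-2}\beta$ \cite{EKPS00}.

\begin{thm}\label{thm:models}
In either model let $d<\drec$. There is a randomized algorithm with the following properties, which hold with probability $1-o(1)$ over the instance. Its output is within $o(1)$ of the Gibbs measure in total variation. It estimates the partition function within a factor $1+o(1)$ with probability $1-o(1)$. Its expected running time is $n^{O(1)}$ if $\beta<\infty$, and $n^{O(\log n)}$ for proper colorings.
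\end{thm}

We do not prove hardness above the threshold, and we do not obtain polynomial time for hard constraints. The exponent $A$ depends on the model and is not optimized.

\section{Comparison of Glauber dynamics}\label{sec:comp}

Let $\mu$ be any probability measure on a finite product space. Its Glauber semigroup $P_t=e^{-t\cL}$ is self-adjoint in $L^2(\mu)$. Its Dirichlet form is
\[
\cE(f)=\mu(f\cL f)=\sum_i\min_{g}\mu\big((f-g)^2\big)\,,
\]
where the $i$-th minimum is over functions $g$ that do not depend on $x_i$. From now on $T,T'$ are independent exponential variables of mean one. The spectral theorem gives
\begin{align}
\cE(P_tg)&\le\mu(g^2)/(2t)\,,\label{eq:smooth}\\
\E\,\mu\big((P_{Tt}\phi)^2\big)&=\mu\big(\phi\,(1+2t\cL)^{-1}\phi\big)=\sup_f\frac{\mu(\phi f)^2}{\mu(f^2)+2t\,\cE(f)}\,.\label{eq:var}
\end{align}

The next lemma says that running the dynamics of a slightly wrong measure leaves about the same information. It matters that the errors are multiplicative.

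\begin{lemma}\label{lem:comp}
Let $\mu'=h\mu$ be a probability measure with $\Lambda^{-1}\le h\le\Lambda$, and let $X\sim\mu'$. Let $W_t$ and $W'_t$ be the Glauber dynamics for $\mu$ and for $\mu'$, both started at $X$. For a scalar or vector function $\phi$ put
\[
\sI(t)=\E\big|\E[\phi(X)|W_t]\big|^2\,,\qquad\sI'(t)=\E\big|\E[\phi(X)|W'_t]\big|^2\,.
\]
Then
\[
{\rm(a)}\quad\sI(t)\le2\,\E\,\sI'(Tt/\Lambda^2)\,,\qquad\qquad{\rm(b)}\quad\sI'(t)\le9\,\E\,\sI(Tt/\Lambda^2)\,.
\]
\end{lemma}
\begin{proof}
It suffices to treat scalar $\phi$. Primes refer to $\mu'$. The formula for $\cE$ shows that $\Lambda^{-1}\cE\le\cE'\le\Lambda\cE$. By reversibility, $W_t$ has law $(P_th)\mu$ and
\begin{equation}\label{eq:I}
\sI'(t)=\mu'\big((P'_t\phi)^2\big)\,,\qquad\sI(t)=\mu\big((P_t(h\phi))^2/P_th\big)\,.
\end{equation}

(a) Let $g(W_t)=\E[\phi(X)|W_t]$ and $f=P_tg$. Then $\mu'(\phi f)=\sI(t)$ and $\mu'(f^2)\le\sI(t)$. By (\ref{eq:smooth}),
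\[
\cE'(f)\le\Lambda\,\mu(g^2)/(2t)\le\Lambda^2\,\sI(t)/(2t)\,.
\]
Insert $f$ in (\ref{eq:var}), written for $\mu'$ and time $t/\Lambda^2$.

(b) Write $\sI'=\sI'(t)$, $\tau=t/\Lambda^2$, $\overline\sI=\E\,\sI(T\tau)$ and $f=P'_{2t}\phi$. Then $\mu'(\phi f)=\sI'$ and $\mu'(f^2)\le\sI'$. By (\ref{eq:smooth}), $\tau\cE(f)\le\sI'/(2\Lambda)$. Split
\[
\sI'=\E\big[\phi(X)f(W_{T\tau})\big]+\E\big[\phi(X)\big(f(X)-f(W_{T\tau})\big)\big]\,.
\]
We have $\E(f(X)-f(W_{T\tau}))^2\le2\Lambda\tau\cE(f)\le\sI'$. Hence $\E f(W_{T\tau})^2\le4\sI'$, and the first term is at most $2(\overline\sI\,\sI')^{1/2}$.

The second term equals $\mu\big(h\phi\;\tau\cL(1+\tau\cL)^{-1}f\big)$. Use Cauchy--Schwarz and the inequality $z/(1+z)^2\le2/(1+2z)$. By (\ref{eq:var}) and (\ref{eq:I}), its square is at most
\[
2\tau\cE(f)\;\E\,\mu\big((P_{T\tau}(h\phi))^2\big)\le\sI'\,\overline\sI\,.
\]
Thus $\sI'\le3(\overline\sI\,\sI')^{1/2}$.
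\end{proof}

\section{Random graph properties}\label{sec:graph}

Below, $C$ denotes constants that depend only on the model. Constants $C'$ may also depend on the auxiliary parameters $s,r,B,\eps,K,\kappa$. Neither depends on $n$, and both may change from line to line.

The recursion removes variables. We therefore consider \emph{systems of size $N\le n$}, on the variables $[N]$, with the same intensities (\ref{eq:intensity}). We keep the normalization $\hp_x=n^{-1}\sum_{i\le N}e_{x_i}$, so (\ref{eq:posterior}) remains valid up to its constant. Put $\Delta=\hp_X-p$. In this section $N\ge n-\sqrt n$, which gives $\E|\Delta|^2\le C/n$.

The \emph{ball} of radius $s$ around $o$ consists of the set $I$ of variables at distance less than $s$, their $Z_i$, and the function nodes that meet $I$. Let $J=(j_1,\dots,j_L)$ list the labels in the slots of these nodes that lie outside $I$. The ball is \emph{tree-like} if it becomes a tree $y$ when those slots are treated as distinct leaves. The \emph{cavity system} consists of the variables outside $I$ and the observations that involve only them.

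\begin{propo}\label{prop:ball}
We have $\E|I|\le C'$, and the ball is tree-like with probability at least $1-C'/n$. On this event, the joint law of $y$,  $J$, $X_I$ and the cavity system is obtained as follows. Draw $y\sim\sP$, then a system of size $N-|I|$, then iid uniform labels $J$ in that system. Give each value $x_I$ the weight
\begin{equation}\label{eq:ball}
c_y\,e^{\zeta}\prod_{i\in I}p_i(x_i)\,e^{-\lambda(\Theta'(x_i)-\overline d)}\prod_{a\in y}\psi_a\,.
\end{equation}
Here $c_y\le1$ depends only on $y,N,n$ and tends to $1$ for fixed $y$. Also $|\zeta|\le C|I|\min(1,|\Delta|+|I|/n)$, with $\Delta$ that of the cavity system.
\end{propo}
\begin{proof}
The graph can be obtained by thinning a reference graph whose intensities are multiplied by $M$. The size of the ball is thus dominated by that of a Galton--Watson tree with all moments finite. A repeated label among the explored slots then has probability $O(1/n)$.

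Now fix a labelled tree. Given $X$, the event that its function nodes are exactly those meeting $I$ has density
\[
\prod_{a\in y}\lambda n^{1-|\da|}\psi_a(X_{\da})\;\exp\big\{-\lambda n\big[\Theta(\hp_X)-\Theta(\hp_{X_{I^c}})\big]\big\}\,.
\]
It is independent of the function nodes that avoid $I$. The powers of $n$ multiply to $n^{-(|I|-1+L)}$. The number of labellings is $(N-1)\cdots(N-|I|+1)(N-|I|)^L$. The product of these two numbers is $c_y$. The choice of the parent's slot gives the factors $k$ in $\sP$. Finally, $\Theta$ has bounded first and second derivatives on sub-probability vectors, so the exponent is $-\lambda\sum_{i\in I}\Theta'(x_i)+\zeta$.
\end{proof}

In particular $(y,X_o,X_J)$ converges in total variation to its law on the planted tree.

Fix a radius $r$ and $B\ge2$. Call $j$ \emph{good} if its ball of radius $r$ is tree-like with $|y|\le B$. A \emph{local statistic} is an average $N^{-1}\sum_jg_j$. Here $g_j$ is a fixed bounded function of $(y,X_j,X_J)$ if $j$ is good, and a fixed bounded function of $X_j$ otherwise.

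\begin{propo}\label{prop:local}
Each variable is interior to the ball of at most $B^r$ good variables. A local statistic has variance at most $C'/n$.
\end{propo}
\begin{proof}
An interior variable is joined to the center by a path of length less than $r$ whose variables have at most $B$ neighbors each. This gives the first claim.

Adding or deleting a node of arity $k$ therefore changes at most $2kB^r$ terms. Realize the graph by thinning, as above. Resampling $(X_i,Z_i)$ changes at most $C'(1+D_i)$ terms, where $D_i$ is the total arity of the nodes containing $i$ before thinning. The arities and the $D_i$ have bounded second moments. The Efron--Stein inequality and its Poisson version give the bound.
\end{proof}

\section{Proof of Theorem \ref{thm:dyn} (correlations)}\label{sec:dyn}

\subsection{Noisy pins}

A \emph{pin} is an extra observation $(i,\xi,v)$. The label $i\in[N]$ and the symbol $\xi\in\cX$ are uniform, and $v\in\{0,1\}$ has mean $(1+\ind(X_i=\xi))/3$. Pins are independent given $X$.

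Take a system of size $N$ with a list $V$ of $u$ pins. In this section $W_t$ is the Glauber dynamics for $\prob\{X\in\cdot\,|Y,V\}$, started at $X$. Let $V'_1,V'_2,\dots$ be further pins, which the dynamics does not use, and set
\[
\cG_\ell=\sigma(Y,V,W_t,V'_1,\dots,V'_\ell)\,.
\]
Write $m_J=\prob\{X_J\in\cdot\,|\cG_\ell\}$ and $\delta_j=m_j-\mu_j$. The marginal $\mu_j$ is always conditioned on $Y$ alone. Define
\[
q_\ell=\frac1N\sum_j|\delta_j|^2\,,\qquad\Gamma_\ell=\frac1{N^2}\sum_{i,j}|m_{ij}-m_i\otimes m_j|^2\,,\qquad a(N,u,t)=\E q_0\le2\,.
\]

\begin{lemma}\label{lem:pins}
{\rm(a)} For $J$ uniform in $[N]^L$ we have $\E_J|m_J-\otimes_lm_{j_l}|^2\le C^L\Gamma_\ell$.

{\rm(b)} $\E q_\ell$ is nondecreasing in $\ell$, and $\sum_{\ell<K}\E\Gamma_\ell\le3|\cX|\,\E q_K$.

{\rm(c)} $\E q_K\le2\,\E\,a(N,u+K,Tt/4^K)$.
\end{lemma}
\begin{proof}
(a) Let $S_i(X)=e_{X_i}-m_i$. Let $X^1,X^2$ be independent samples given $\cG_\ell$, and put $Q=N^{-1}\sum_iS_i(X^1)\cdot S_i(X^2)$, so that $|Q|\le2$. The difference $m_J-\otimes_lm_{j_l}$ is a sum over subsets $U\subseteq[L]$ with $|U|\ge2$. The term $U$ is $\E[\otimes_{l\in U}S_{j_l}|\cG_\ell]$ tensored with probability vectors. Moreover
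\[
\E_J\big|\E[\otimes_{l\in U}S_{j_l}|\cG_\ell]\big|^2=\E[Q^{|U|}|\cG_\ell]\le2^{|U|-2}\,\E[Q^2|\cG_\ell]=2^{|U|-2}\,\Gamma_\ell\,.
\]

(b) The $\delta_j$ are martingales in $\ell$. Observing the bit $v$ changes $m_j$ in mean square by
\[
\frac{|{\rm Cov}(e_{X_j},v|\cG_\ell)|^2}{{\rm Var}(v|\cG_\ell)}\ge\frac49\,\big|{\rm Cov}\big(e_{X_j},\ind(X_i=\xi)\big|\cG_\ell\big)\big|^2\,.
\]
Average over $i,j,\xi$ and sum over $\ell$.

(c) Apply Lemma \ref{lem:comp}(a), with $\Lambda=2^K$, to the posteriors without and with the $K$ new pins.
\end{proof}

\subsection{A first estimate}

Fix a regular value $\lambda_0$. Let $\widehat\rho$ be the empirical law of $\mu_1,\dots,\mu_N$, and let ${\sf d}$ be the Wasserstein-$1$ distance.

\begin{lemma}\label{lem:apriori}
Fix $\eps>0$ and $K$. Let $\lambda$ be close enough to $\lambda_0$ and $n$ large, and let $N\ge n-\sqrt n$, $u\le\sqrt n$, $t\ge n$, $\ell\le K$. There are $Y$-measurable vectors $\widetilde\mu_j$, in a finite set ${\cal A}$ of probability vectors that does not depend on $n$, with the following properties. With probability at least $1-C'/n$,
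\begin{equation}\label{eq:typical}
q_\ell\le\eps\,,\qquad\frac1N\sum_j|\mu_j-\widetilde\mu_j|^2\le\eps\,,\qquad{\sf d}(\widehat\rho,\rho_{\lambda_0})\le\sqrt\eps\,.
\end{equation}
Moreover, for each $\nu\in{\cal A}$,
\begin{equation}\label{eq:meanfield}
\E\Big|\frac1N\sum_j\ind(\widetilde\mu_j=\nu)\,\delta_j\Big|^2\le\frac{C'}n\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\eps'$ be much smaller than $\eps$. Choose $r$ so that $\eps_r(\lambda_0)<\eps'$ and the law of $F_y(p,\dots,p)$ at depth $r$ is within $\eps'$ of $\rho_{\lambda_0}$. Choose $B$ so that the planted tree has $|y|>B$ with probability less than $\eps'$. These inequalities persist near $\lambda_0$.

For good $j$ put $\nu_j=F_y(p,\dots,p)$, $\nu_j^+=F_y(e_{X_{j_1}},\dots,e_{X_{j_L}})$ and $g_j=|\nu^+_j-\nu_j|^2$. Otherwise put $\nu_j=p$ and $g_j=2$. The local statistic $\overline g=N^{-1}\sum_jg_j$ has mean at most $4\eps'$ for large $n$.

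Let $j$ be good, with no pin in the interior $I$ of its ball. By Proposition \ref{prop:local} this excludes only $O(\sqrt n)$ good variables. Let $\mu'$ be the posterior given $Y$ and all $u+\ell$ pins, and put $\nu^*_j=\mu'(X_j\in\cdot\,|X_{I^c})$. By (\ref{eq:posterior}) and the expansion of $\Theta$ used above,
\[
|\nu_j^*-\nu_j^+|\le C'(|\Delta|+1/n)\,.
\]
Given $X_{I^c}$, the law of $X_I$ is within a factor $C'$ of a product measure. It therefore satisfies a Poincar\'e inequality with constant $C'$. Hence $\phi=e_{X_j}-\nu_j^*$ obeys $|\mu'(\phi f)|^2\le C'\cE'(f)$ for all $f$. Lemma \ref{lem:comp}(a) and (\ref{eq:var}) give
\[
\E\big|\E[\phi|\cG_\ell]\big|^2\le C'/t\le C'/n\,,
\]
conditionally on $Y$ and the pins. Now write $m_j-\nu_j$ as the conditional expectation of $\phi+(\nu_j^*-\nu_j^+)+(\nu_j^+-\nu_j)$. This yields
\[
\frac1N\sum_j|m_j-\nu_j|^2\le3\,\E[\overline g|\cG_\ell]+\frac{C'}{\sqrt n}+R\,,\qquad R\ge0\,,\quad\E R\le\frac{C'}n\,.
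\]
By Proposition \ref{prop:local} and the inequalities of Chebyshev and Markov, the right side is at most $20\eps'$ with probability $1-C'/n$. The same argument applies to $\mu_j$ in place of $m_j$. In that case there are no pins and $\E[\phi|Y]=0$.

Let $\widetilde\mu_j$ be $\nu_j$ rounded to a finite net ${\cal A}$ of mesh $\eps'$. The frequencies of its values are local statistics. So they are within any fixed distance of their values on the planted tree, with probability $1-C'/n$. This proves (\ref{eq:typical}).

The vector in (\ref{eq:meanfield}) equals $\E[H|\cG_\ell]-\E[H|Y]$, where $H=N^{-1}\sum_j\ind(\widetilde\mu_j=\nu)\,e_{X_j}$. This is a local statistic, and its variance bounds the left side of (\ref{eq:meanfield}).
\end{proof}

\subsection{Attaching a tree}

Fix a tree $y$ of depth $s$, and attach its leaves to iid uniform labels $J$ in a system of size $N$. To lighten notation write $\mu_l,m_l,\delta_l$ for $\mu_{j_l},m_{j_l},\delta_{j_l}$. Let $\widetilde\bw$ be $\bw_y(X_J)$ with the factor $e^\zeta$ of (\ref{eq:ball}) inserted in the sum (\ref{eq:w}). Let $\widetilde w$ be the sum of its coordinates. With $F=F_y(\mu_1,\dots,\mu_L)$, put
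\[
\Phi_\ell=\big|\E[\widetilde\bw-F\widetilde w\,|\cG_\ell]\big|^2\Big/\,\E[\widetilde w\,|\cG_\ell]\,.
\]
Since $\Phi_\ell\le2\,\E[\widetilde w|\cG_\ell]$, we always have $\Phi_\ell\le C^{|y|}$.

\begin{lemma}\label{lem:static}
Under the conditions of Lemma \ref{lem:apriori}, with $C_1=4|\cX|M^4$,
\[
\E\Phi_\ell\le\big[C_1\chi_y(\rho_{\lambda_0})+C^{|y|}\sqrt\eps\,\big]\,\E q_\ell+C^{|y|}\,\E\Gamma_\ell+C'C^{|y|}/n\,.
\]
\end{lemma}
\begin{proof}
Put $\overline w=w_y[\otimes_l\mu_l]$. Each leaf belongs to a single function node of $y$. Hence
\begin{equation}\label{eq:soft}
\parbox{0.8\textwidth}{$w_y\le C^{|y|}$, \ $\overline w\ge C^{-|y|}$, \ and replacing one $\mu_l$ by any probability vector changes $\overline w$ by a factor of at most $M$.}
\end{equation}
Let $\varphi=\bw_y-Fw_y$, so that $\varphi[\otimes_l\mu_l]=0$. Define
\begin{align*}
D_l&=\varphi\big[\delta_l\otimes\textstyle\bigotimes_{l'\ne l}\mu_{l'}\big]\,,\\
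\eta^2&=|m_J-\otimes_lm_l|^2+\sum_{l\ne l'}|\delta_l|^2|\delta_{l'}|^2+\E[|\Delta|^2|\cG_\ell]+n^{-2}\,.
\end{align*}
By multilinearity, the vector in the numerator of $\Phi_\ell$ is $\sum_lD_l+O(C^{|y|}\eta)$. All the $\delta_l$ except the largest have norm at most $\sqrt\eta$. So for $\eta\le1$, (\ref{eq:soft}) shows that the denominator is at least $\overline w/M-C^{|y|}\sqrt\eta$. If this is less than $\overline w/(2M)$, then $\eta\ge C^{-|y|}$ and we use the trivial bound on $\Phi_\ell$. In all cases
\begin{equation}\label{eq:linear}
\Phi_\ell\le4M\,\Big|\sum_lD_l\Big|^2\Big/\overline w+C^{|y|}\eta^2\,.
\end{equation}
The complement of the event (\ref{eq:typical}) contributes at most $C'C^{|y|}/n$. On that event, we average (\ref{eq:linear}) over $J$ at fixed $\cG_\ell$.

\emph{Remainder.} By Lemma \ref{lem:pins}(a),
\[
\E_J\eta^2\le C^{|y|}\Gamma_\ell+L^2q_\ell^2+\E[|\Delta|^2|\cG_\ell]+n^{-2}\,,
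\]
and $q_\ell^2\le\eps q_\ell$.

\emph{Diagonal terms.} The vector $F$ is a convex combination of the values of $F_y$ obtained by replacing $\mu_l$ with a point mass. Hence $|D_l|\le M\overline w\,\omega_l\|\delta_l\|_1$ by (\ref{eq:soft}). The factor $\omega_l$ does not depend on $j_l$. Replacing $\mu_l$ in $\overline w$ by an independent sample from $\widehat\rho$ costs one more factor $M$. Therefore
\[
\E_J\sum_l|D_l|^2/\overline w\le|\cX|M^3\chi_y(\widehat\rho)\,q_\ell\,.
\]
The integrand defining $\chi_y$ is Lipschitz with constant $C^{|y|}$, so $\chi_y(\widehat\rho)\le\chi_y(\rho_{\lambda_0})+C^{|y|}\sqrt\eps$.

\emph{Off-diagonal terms.} For $l\ne l'$, averaging over the other labels gives
\[
\E_J\,D_l\cdot D_{l'}/\overline w=\frac1{N^2}\sum_{i,j\in[N]}\delta_i^{T}H(\mu_i,\mu_j)\,\delta_j\,.
\]
The matrix function $H$ is bounded and Lipschitz, with constant $C^{|y|}$. Replacing $\mu_i,\mu_j$ by $\widetilde\mu_i,\widetilde\mu_j$ costs at most $C^{|y|}\sqrt\eps\,q_\ell$, by Cauchy--Schwarz and (\ref{eq:typical}). What remains is at most
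\[
C^{|y|}\Big(\sum_{\nu\in{\cal A}}\Big|\frac1N\sum_j\ind(\widetilde\mu_j=\nu)\,\delta_j\Big|\Big)^2\,.
\]
By (\ref{eq:meanfield}) this has mean at most $C'C^{|y|}/n$. Adding the three contributions proves the lemma.
\end{proof}

\subsection{The recursion}

For $\kappa\in(0,1/2)$ let
\[
\Psi(v,t)=e^{\kappa v}/n+(n/t)^\kappa\,.
\]
Let $A_*$ be the least constant such that $a(N,u,t)\le A_*\Psi(u+n-N,t)$ for all $1\le N\le n$, $u\ge0$ and $t>0$. It is finite because $a\le2$. We will show that $A_*\le C'$ for a suitable $\kappa$, all $\lambda$ near $\lambda_0$ and all large $n$.

Put $v=u+n-N$. If $v>\sqrt n$ then $\Psi\ge1$, so we may assume $v\le\sqrt n$. Pick a uniform variable $o$ and explore its ball of radius $s$. Call the ball \emph{clean} if it is tree-like and no pin of $V$ lies in $I$. By Proposition \ref{prop:ball}, this fails with probability at most $C'(u+1)/n\le C'\Psi(v,t)$.

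Among $Y$-measurable vectors, $\mu_o$ is the closest to $m_o$ in mean square. When the ball is tree-like we may therefore replace $\mu_o$ by $F$, the value of $F_y$ at the marginals of the cavity system. Thus $a(N,u,t)$ is at most $C'\Psi(v,t)$ plus the contribution of clean balls to
\[
\E\big|\E[e_{X_o}-F\,|Y,V,W_t]\big|^2\,.
\]

Suppose the ball is clean. Let $\mu^0$ be the posterior of the cavity system given its data and $V$. The posterior given $(Y,V)$ has a density with values in $[\Lambda^{-1},\Lambda]$ with respect to $\bigotimes_{i\in I}p_i\otimes\mu^0$, where $\Lambda=C^{|y|}$. By Lemma \ref{lem:comp}(b), at the price of a factor $9$ we may run the dynamics of this product instead, for time $\tau=Tt/\Lambda^2$.

The product dynamics consists of the cavity dynamics and of independent resampling in $I$. Once every variable of $I$ has been updated, its $I$-component is independent of everything else. Discarding that component costs at most $2|I|e^{-\tau}$. Revealing $\ell$ further pins of the cavity system can only increase the second moment.

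Given the cavity spins, summing (\ref{eq:ball}) over $x_I$ gives $c_y\widetilde w$. By Bayes' rule, the conditional mean of $e_{X_o}-F$ is then $\E[\widetilde\bw-F\widetilde w|\cG_\ell]/\E[\widetilde w|\cG_\ell]$. Proposition \ref{prop:ball} therefore gives, for every $\ell$,
\begin{equation}\label{eq:cavity}
a(N,u,t)\le C'\Psi(v,t)+9\int\E\big[\Phi_\ell+C^{|y|}e^{-\tau}\big]\,\sP(\de y)\,.
\end{equation}
Here $\Phi_\ell$ refers to a system of size $N-|I|$, with $u$ pins and time $\tau$.

Average (\ref{eq:cavity}) over $0\le\ell<K$, and fix $y$ and $T$. If $\tau<n$ or $v+|y|>\sqrt n$, the integrand is at most $C^{|y|}\Psi(v+|y|,\tau)$. Otherwise Lemmas \ref{lem:static} and \ref{lem:pins}(b),(c) bound its average by
\[
2\big[C_1\chi_y(\rho_{\lambda_0})+C^{|y|}(\sqrt\eps+1/K)\big]\,A_*\,\E_{T'}\Psi(v+|y|+K,\,T'\tau/4^K)+C'C^{|y|}/n\,.
\]
With $\gamma_\kappa=\E\,T^{-\kappa}$ we have
\[
\E_{T,T'}\Psi(v+|y|+K,\,T'\tau/4^K)\le\gamma_\kappa^2\,C^{\kappa(|y|+K)}\,\Psi(v,t)\,.
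\]
Since $|y|$ has all exponential moments, we conclude that $A_*\le\theta A_*+C'$, where
\[
\theta=18\,\gamma_\kappa^2\int\big[C_1\chi_y(\rho_{\lambda_0})+C^{|y|}(\sqrt\eps+1/K)\big]\,C^{\kappa(|y|+K)}\,\sP(\de y)\,.
\]
We now choose the parameters, first at $\lambda=\lambda_0$.
\begin{enumerate}
\item By regularity, take $s$ with $18\,C_1\chi_s(\lambda_0)<1/8$.
\item Take $\eps$ and $K$ with $18(\sqrt\eps+1/K)\int C^{|y|}\,\sP(\de y)<1/8$.
\item By dominated convergence, take $\kappa$ so small that $\theta<1/2$.
\end{enumerate}
The last inequality persists for $\lambda$ near $\lambda_0$. Hence $A_*\le2C'$ there.

For $t\ge n^{1+1/\kappa}$ we obtain $\E q_0=a(n,0,t)\le C'/n$. Lemma \ref{lem:pins}(b),(c) with $K=1$ gives
\[
\E\Gamma_0\le6|\cX|\,\E\,a(n,1,Tt/4)\le C'/n\,.
\]
Finally,
\[
|m_J-\otimes_l\mu_{j_l}|\le|m_J-\otimes_lm_{j_l}|+\sum_l|\delta_{j_l}|\,,
\]
so Lemma \ref{lem:pins}(a) yields (\ref{eq:dyn}) near $\lambda_0$. A compact set is covered by finitely many such neighborhoods. This proves Theorem \ref{thm:dyn}. \qed

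\section{Proof of Theorem \ref{thm:sample} (sampling)}\label{sec:sample}

Take $A$ from Theorem \ref{thm:dyn} for the compact set $[0,1]$. Regard the assignment to batches as part of the data. This does not change $\mu$ or $\sZ$, and by convexity it can only increase the errors. Write $Y_b=(Z,\cB_1,\dots,\cB_b)$. Let $\sP_0$ be the reference law of one batch. Given $X$, a batch has density $h_b(X)$ with respect to $\sP_0$.

\medskip\noindent
{\bf The tilted process.}
The dynamics used at step $b$ preserves $\mu^{(b-1)}$. By induction on $b$, for every function $g$,
\begin{equation}\label{eq:unbiased}
\E\big[\widehat h_1\cdots\widehat h_b\;g(\sigma_b)\,\big|Y_n\big]=\mu^{(0)}(h_1\cdots h_b\,g)\,.
\end{equation}
In particular $U=\sZ^{-1}\prod_b\widehat h_b$ has conditional mean one, and $\E[Ug(\sigma_n)|Y_n]=\mu(g)$.

Let $\prob^*$ be the joint law of the data and one particle, reweighted by $U$. It can be generated sequentially. At step $b$, make the $n$ runs, then draw $\cB_b$ with density $\widehat h_b$ with respect to $\sP_0$, then select $\sigma_b$. By (\ref{eq:unbiased}), the pair $(Y_{b-1},\sigma_{b-1})$ has under $\prob^*$ the law of $(Y_{b-1},X)$.

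Since $\sZ=\prod_b\mu^{(b-1)}(h_b)$, we have
\[
\E^*\log U=\sum_{b=1}^n\E^*\int\widehat h_b\log\frac{\widehat h_b}{\mu^{(b-1)}(h_b)}\,\de\sP_0\,.
\]
For a fixed batch, $\widehat h_b$ has conditional mean $\mu^{(b-1)}(h_b)$ given $Y_{b-1}$. Define the $Y_{b-1}$-measurable function of the batch
\[
\overline h_b=e^{-(\Theta(p)-\alpha)}\prod_{a\in\cB_b}\psi_a\big[\otimes_{i\in\da}\mu^{(b-1)}_i\big]\,.
\]
Let $D(f\|g)=\int(f\log(f/g)-f+g)\,\de\sP_0$, so that $0\le D(f\|g)\le\int(f-g)^2/g\;\de\sP_0$. The $b$-th term above equals
\[
\E^*D(\widehat h_b\|\overline h_b)-\E^*D\big(\mu^{(b-1)}(h_b)\|\overline h_b\big)\le\E^*\int(\widehat h_b-\overline h_b)^2/\overline h_b\;\de\sP_0\,.
\]

Let $L$ be the number of slots in the batch. Under $\sP_0$ it has all exponential moments, and the labels $J$ of the slots are iid uniform. Both $h_b$ and $1/\overline h_b$ are at most $C^{L+1}$. Given $\sigma_{b-1}$ and $Y_{b-1}$, the variance of $\widehat h_b$ is thus at most $C^{L+1}/n$. By reversibility, its conditional mean is distributed as $\E[h_b(X)|Y_{b-1},W_t]$. This differs from $\overline h_b$ by at most
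\[
C^{L+1}\Big(\big|\prob\{X_J\in\cdot\,|Y_{b-1},W_t\}-\otimes_l\mu^{(b-1)}_{j_l}\big|+\E\big[|\Delta|\,\big|Y_{b-1},W_t\big]\Big)\,.
\]
By Theorem \ref{thm:dyn} each term in the sum over $b$ is at most $C/n$. Hence $\E^*\log U\le C$.

\medskip\noindent
{\bf Resampling.}
Since $\E^*[1/U]\le1$, we get $\E^*(\log U)_+\le C+1$. By Markov's inequality,
\[
\E\big[U\,\ind(U>\sqrt n)\big]=\prob^*\{U>\sqrt n\}\le C/\log n\,.
\]
Let $U_1,\dots,U_n$ be the normalized weights of the $n$ particles, so that $\widehat\sZ/\sZ=n^{-1}\sum_kU_k$. They are iid given the data. Truncating them at $\sqrt n$ gives
\[
\E\big|\widehat\sZ/\sZ-1\big|\le2\,\E\big[U\,\ind(U>\sqrt n)\big]+n^{-1/4}\le C/\log n\,.
\]
Let $0\le g\le1$, and let $g_k$ be its value at the final state of particle $k$. Then
\[
\Big|\frac{\sum_kU_kg_k}{\sum_kU_k}-\frac1n\sum_kU_kg_k\Big|\le\big|\widehat\sZ/\sZ-1\big|\,.
\]
Given the data, the first term has mean $\E[g(\widehat X)|Y_n]$ and the second has mean $\mu(g)$. Taking the supremum over $g$ gives the total variation bound. \qed

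\section{Proof of Theorem \ref{thm:models} (spin glasses and colorings)}\label{sec:models}

\subsection{Finite temperature}

By symmetry $F_y(p,\dots,p)=p$, so $\rho_\lambda$ is concentrated at $p$. The planted tree at a smaller density is obtained by deleting function nodes at random, together with their descendants. Hence $\eps_s(\lambda)\le\eps_s(1)$, which tends to zero for $d<\drec$.

For the $k$-spin glass with $k>2$ all the $\omega_l$ vanish. In the other cases $\chi_s(\lambda)=2(\lambda d\vartheta^2)^s$. Here $\vartheta=\tanh\beta$ for the spin glass, and $\vartheta=(1-e^{-\beta})/(q-1+e^{-\beta})$ for the Potts model. The Kesten--Stigum bound \cite{KS66} gives $\drec\le\vartheta^{-2}$. So every $\lambda\in[0,1]$ is regular, and Theorem \ref{thm:sample} applies to the planted system.

For the spin glass, $\mu$ is the Gibbs measure. For the Potts model, $\Theta(\nu)=\Theta(p)-c\,|\nu-p|^2$ on probability vectors, with $c>0$. The Gibbs measure is then proportional to $\mu(x)f(x)$, where
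\[
f(x)=e^{-cn|\hp_x-p|^2}\le1\,.
\]
In the planted system $\E\,\mu(n|\hp_x-p|^2)\le1$. By Jensen's inequality, $1/\mu(f)$ is bounded in probability. Run the sampler $n$ times, accept each output with probability $f$, and return the first accepted one. The total variation error is $o(1)$ in probability. The partition function is $\sZ\,\mu(f)$ times an explicit factor, and the average of $f$ over the outputs estimates $\mu(f)$.

It remains to remove the planting. We use the following published result, from \cite{CEJKK18} for $\beta<\infty$ and from \cite{CKM20} for colorings. \emph{In these models $\drec$ is at most the condensation threshold. Below the condensation threshold, the random instance and the planted instance are mutually contiguous.}

The usual versions of the planted ensemble differ from ours only by $o(1)$ in total variation and by the exclusion of repeated labels and repeated edges. Given $X$, the probability of having no such repetitions is bounded below. So a property of the instance that holds with probability $1-o(1)$ in our planted system does so for the Erd\H{o}s--R\'enyi instance as well. The guarantees of the algorithm are such properties. This proves the theorem for $\beta<\infty$.

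\subsection{Proper colorings}

Let $d<\drec$ at $\beta=\infty$. We run the algorithm on the Potts model with $\beta=3\log n$. The planted systems at this $\beta$ and at $\beta=\infty$ are within $o(1)$ in total variation, jointly with $X$. In particular, a sample from the posterior is a proper coloring with probability $1-o(1)$. Since $1/\mu(f)$ is bounded in probability, the same holds for the Gibbs measure. So it suffices to treat $\beta=3\log n$.

The function $\psi$ is still at most $2$, but its minimum is now of order $n^{-3}$. We go through the places where a lower bound on $\psi$ was used.
\begin{enumerate}
\item By color symmetry, $\mu_j=p$ exactly in every system. Recall that $\mu_j$ is not conditioned on pins. Take $\widetilde\mu_j=p$. Then $\overline w=1$, and $\overline w$ does not change when one $\mu_l$ is replaced by any probability vector. So (\ref{eq:soft}) holds with constants free of $n$. The two Lipschitz bounds in Lemma \ref{lem:static} are not needed, since $\widehat\rho=\rho_{\lambda_0}$ and $\widetilde\mu_j=\mu_j$. Also $\overline h_b=1$.
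\item At fixed depth the planted tree converges in total variation to the one at $\beta=\infty$, and $\eps_r$ and $\chi_s$ converge too. The parameters $s,r,B$ can therefore be chosen at $\beta=\infty$, where every $\lambda\in[0,1]$ is regular by the argument above.
\item The Poincar\'e constant in Lemma \ref{lem:apriori} becomes $n^{C'}$. The lemma holds for $t\ge t_0$, with $t_0=n^{C'}$.
\item In the recursion, $\Lambda=n^{C|y|}$. Use $\Psi(v,t)=e^{\kappa v}/n+(t_0/t)^{\kappa/\log n}$, and distinguish cases according to whether $\tau<t_0$. Since $\Lambda^{2\kappa/\log n}=e^{2C\kappa|y|}$, the bound on $\theta$ keeps its form.
\end{enumerate}
All the other estimates use only the upper bound on $\psi$. Thus (\ref{eq:dyn}) holds for $t\ge t_0\,n^{(\log n)/\kappa}$. Section \ref{sec:sample}, the rejection step and the contiguity argument then apply with this value of $t$. The running time is $n^{O(\log n)}$. \qed

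\end{document}
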